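# No fixed number of PPT channels breaks entanglement

Claude

*Autonomous unpublished manuscript*

**Abstract.** The PPT-squared conjecture was recently disproved, which leaves the question of whether three PPT channels, or some other fixed number, always compose to an entanglement-breaking channel. We show that no number suffices. For all $k$ and $r$ there is a unital PPT channel whose $k$-th power has Schmidt number greater than $r$. The largest entanglement-breaking index in dimension $d$ grows at least as $\log\log d$, and in infinite dimension there is a PPT channel with no entanglement-breaking power. We also show that the powers of the PPT mapping cone form a strict hierarchy whose intersection is the cone of entanglement-breaking maps.

## 1. Introduction

A linear map $\Phi:M_a\to M_b$ is *PPT* if both $\Phi$ and $X\mapsto\Phi(X^{\mathsf T})$ are completely positive (CP). A *channel* is a trace-preserving CP map. The *Schmidt number* $\operatorname{SN}(\Phi)$ of a CP map is the least $r$ such that $\Phi$ has a Kraus representation by operators of rank at most $r$.

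The maps with $\operatorname{SN}\le1$ are the *entanglement-breaking* (EB), or superpositive, maps. They are the maps with separable Choi matrix [HSR]. The *EB index* of $\Phi:M_d\to M_d$ is the least $k$ for which $\Phi^k$ is EB.

Johnston and Størmer [JS] identified mapping cones with super-homogeneous operator systems, and studied the cones that are semigroups under composition. The PPT maps form such a semigroup, and the EB maps form an ideal in it. A basic question is whether a fixed power of the semigroup lies in the ideal. In physical terms: is there a universal bound on the length of a chain of PPT links across which entanglement can be swapped?

### Previous results

Christandl's PPT-squared conjecture [BIRS, CMW] asserted that two factors suffice.

- It holds on $M_3$ [CMW, CYT], for Gaussian channels [CMW], and for diagonal unitary covariant maps [SN].
- The powers of a PPT channel approach the EB cone [KMP]. The EB index is finite for unital PPT channels [RJP] and for PPT channels with a faithful invariant state [HRS].
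- Park [P] proved that every PPT map on a matrix algebra has finite EB index, with a bound depending on the map. He obtained dimension-independent bounds under additional Schmidt-number assumptions.
- In September 2026, OpenAI [O] disproved the conjecture with a PPT channel on $M_{21}$ whose square is not EB.
- Das, Bäuml and Horodecki [DBH] proved that a composition of two PPT channels nevertheless has zero two-way private capacity.

To our knowledge, no composition of three PPT maps was known to preserve entanglement.

### New results

**Theorem 1.** There is an absolute constant $C$ with the following property. For all integers $k,r\ge1$ there are a dimension $d\le(2r)^{C^k}$ and a unital PPT channel $\Phi:M_d\to M_d$ with
$$\operatorname{SN}(\Phi^k)>r .$$
In particular, $\Phi^k$ is not entanglement breaking.

**Corollary 2.**

1. There is $c>0$ such that, for all large $d$, some unital PPT channel on $M_d$ has EB index at least $c\log\log d$.
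2. On a separable infinite-dimensional Hilbert space there is a PPT channel with no EB power.
3. For all $k$ and $\varepsilon>0$ there is a finite-dimensional unital PPT channel $\Phi$ such that the Choi state $\rho$ of $\Phi^k$ satisfies $\frac12\|\rho-\sigma\|_1\ge1-\varepsilon$ for every separable state $\sigma$.

Thus Park's theorem has no dimension-independent form, even an approximate one, and does not extend to infinite dimension.

Let $\mathcal C_k(M_n)$ be the closure of the set of maps $M_n\to M_n$ that are compositions of $k$ PPT maps, through matrix algebras of arbitrary sizes. Direct sums show that this cone is convex. It is invariant under composition with CP maps on either side, so it is a mapping cone.

**Theorem 3.**

1. For every $n$, the intersection $\bigcap_k\mathcal C_k(M_n)$ is the cone of EB maps.
2. For every $k$, we have $\mathcal C_{k+1}(M_n)\subsetneq\mathcal C_k(M_n)$ for all sufficiently large $n$.

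Under the correspondence of [JS], these cones give a strict hierarchy of operator systems, starting at the PPT structure and converging to $\mathrm{OMAX}(M_n)$.

### The idea

Suppose a vector has many decompositions $e=\sum_\omega u_{c,\omega}$, indexed by $c$. Suppose also that every Kraus operator of a map sends $u_{c,\omega}$ into a subspace $V_{c,\omega}$. If a rank-one Kraus operator does not kill $e$, then for *every* $c$ its range lies in some $V_{c,\omega}$. Suitable subspaces make this impossible.

The PPT condition compares only two decompositions at a time, and two outcomes can be recorded in different tensor factors. This gives one PPT step. To iterate, the input space of the step must itself carry decompositions of all its vectors. We therefore take it to be a Fock space, indexed by an infinite tree. The main work is to obtain positivity on the whole tree with only exponential growth. The tree is truncated at the end.

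Detecting entanglement through supports goes back to [H]. The second construction in [O] also combines commuting measurements with a support argument. Adding a dominant separable term to obtain positivity is used in [JL].

## 2. A positive kernel on a tree

Let $\Omega$ be a finite set and $[m]=\{1,\dots,m\}$. An *$(m,\Omega)$-system* on a Hilbert space $\mathcal K$ is a family of bounded operators $s_{c,\alpha}$, for $c\in[m]$ and $\alpha\in\Omega$, such that
$$\sum_{\alpha\in\Omega}s_{c,\alpha}=I\qquad\text{for every }c.$$
The operators need not be self-adjoint or idempotent.

We call the tensor factors of $\mathcal K^{\otimes R}$ *registers*, and write $x^{(p)}$ for $x$ acting on register $p$. For $A\subseteq\Omega$, put
$$V_c^R(A)=\overline{\operatorname{span}}\,\{\operatorname{ran}s_{c,\alpha}^{(p)}:\alpha\in A,\ p\in[R]\}\subseteq\mathcal K^{\otimes R}.$$

Consider the alphabet
$$\Sigma=[m]\times\Omega^2,\qquad \Sigma_c=\{c\}\times\Omega^2,\qquad S=|\Sigma|.$$
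Let $\Sigma^*$ be the set of finite words, including the empty word $\emptyset$. For a letter $\sigma=(c,\alpha,\beta)$, let $\mathcal T_\sigma$ be the list of the eight operators $s_{c,\alpha}^{(p)},s_{c,\beta}^{(p)}$, $p\in[4]$, on $\mathcal K^{\otimes4}$. Put $V_\sigma=V_c^4(\{\alpha,\beta\})$.

Call a kernel $\Theta:\Sigma^*\times\Sigma^*\to B(\mathcal K^{\otimes4})$ *admissible* if, for all $w,w',c,\sigma$:

- **(A1)** $\Theta(w,w')=\Theta(w',w)=\Theta(w,w')^*$;
- **(A2)** $\sum_{\sigma\in\Sigma_c}\Theta(w\sigma,w')=\Theta(w,w')$;
- **(A3)** $\operatorname{ran}\Theta(w\sigma,w')\subseteq V_\sigma$.

For a finitely supported family $\xi=(\xi_w)$ in $\mathcal K^{\otimes4}$, write
$$\Theta[\xi]=\sum_{w,w'}\langle\xi_w,\Theta(w,w')\xi_{w'}\rangle .$$
The kernel is *positive* if $\Theta[\xi]\ge0$ for every such $\xi$.

**Lemma 4.** Suppose that $M\ge64S^3$ and $\|s_{c,\alpha}\|\le M$ for all $c,\alpha$. Then there is a positive admissible kernel with
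$$\Theta(\emptyset,\emptyset)=I,\qquad\|\Theta(w,w')\|\le M^{15(|w|+|w'|)}.$$

**Proof.** *Step 1: an admissible kernel.* Define self-adjoint operators on $\mathcal K$ by
$$h_\emptyset=I,\qquad h_{w(c,\alpha,\beta)}=\tfrac12\big(s_{c,\alpha}h_ws_{c,\beta}^*+s_{c,\beta}h_ws_{c,\alpha}^*\big).$$
Then $\sum_{\sigma\in\Sigma_c}h_{w\sigma}=h_w$ and $\|h_w\|\le M^{2|w|}$. Also $\operatorname{ran}h^{(p)}_{w\sigma}\subseteq V_\sigma$. For distinct registers $p,q$, the kernel
$$G^{pq}(w,w')=\tfrac12\big(h_w^{(p)}h_{w'}^{(q)}+h_w^{(q)}h_{w'}^{(p)}\big)$$
is therefore admissible. It need not be positive.

*Step 2: correction terms.* An *edge* is a quadruple $\pi=(\sigma_+,\sigma_-,t_+,t_-)$ in which $\sigma_+$ and $\sigma_-$ lie in the same $\Sigma_c$, and the operators $t_\pm\in\mathcal T_{\sigma_\pm}$ act on different registers. There are at most $64S^2$ edges. For an edge $\pi$, let $p,q$ be the two remaining registers, and put
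$$G^\pi=G^{pq},\qquad t_\pi=t_+t_-,\qquad\chi_\pi(\sigma)=\delta_{\sigma,\sigma_+}-\delta_{\sigma,\sigma_-}.$$

Define a kernel $D$ to be zero if either argument is empty. Otherwise, for letters $\sigma,\sigma'$ and words $u,u'$, set
$$D(\sigma u,\sigma'u')=\sum_\pi\chi_\pi(\sigma)\chi_\pi(\sigma')\;t_\pi t_\pi^*\;G^\pi(u,u').$$
This kernel is admissible:

- (A1) holds because $t_\pi t_\pi^*$ and $G^\pi$ act on disjoint registers.
- (A2) holds at the empty word because $\sum_{\sigma\in\Sigma_c}\chi_\pi(\sigma)=0$. At other words it is inherited from $G^\pi$.
- (A3) is inherited from $G^\pi$ when $u\ne\emptyset$. When $u=\emptyset$ and $\chi_\pi(\sigma)\neq0$, one of the commuting factors $t_\pm$ lies in $\mathcal T_\sigma$.

For a word $v$, put $D_v(vx,vx')=D(x,x')$, and let $D_v$ vanish unless both arguments begin with $v$. Since $D(\emptyset,\cdot)=0$, the kernel $D_v$ is admissible too. Set
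$$\Theta_0=G^{12},\qquad\Theta_i=\sum_{|v|=i-1}D_v\quad(i\ge1),\qquad\Theta=\sum_{i\ge0}\lambda^{2i}\Theta_i,\qquad\lambda=M^{12}.$$
We have $\Theta_i(w,w')=0$ unless $|w|,|w'|\ge i$. So $\Theta$ is well defined and admissible, and $\Theta(\emptyset,\emptyset)=I$.

Let $L=|w|+|w'|$. Then $\|\Theta_0(w,w')\|\le M^{2L}$. For $1\le i\le L/2$, at most one $v$ contributes to $\Theta_i(w,w')$, so
$$\lambda^{2i}\|\Theta_i(w,w')\|\le M^{24i}\cdot64S^2M^{4+2(L-2i)}\le M^{5+12L}.$$
These terms occur only when $L\ge2$. Summing gives $\|\Theta(w,w')\|\le M^{15L}$.

It remains to prove positivity.

*Step 3: normalizing a test vector.* For $\sigma=(c,\alpha,\beta)$, put $b_\sigma=s_{c,\alpha}/|\Omega|$, so that $\sum_{\sigma\in\Sigma_c}b_\sigma=I$.

Fix $v$ and $c$. By (A1) and (A2), $\Theta[\xi]$ is unchanged if we add a vector $\eta$ to $\xi_v$ and subtract $\eta$ from every $\xi_{v\sigma}$ with $\sigma\in\Sigma_c$. Make this change with $\eta=\sum_{\sigma\in\Sigma_c}b_\sigma^{(1)*}\xi_{v\sigma}$, treating the words $v$ in order of decreasing length. After finitely many changes we may assume that
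$$\sum_{\sigma\in\Sigma_c}b_\sigma^{(1)*}\xi_{v\sigma}=0\qquad\text{for all }v,c.\tag{1}$$

Define seminorms on $\mathcal K^{\otimes4}$ by
$$|\eta|_\emptyset=\|\eta\|,\qquad|\eta|_{w\sigma}=\max_{t\in\mathcal T_\sigma}\|t^*\eta\|.$$
Put $a_w=|\xi_w|_w$ and $z_i^2=\sum_{|w|=i}a_w^2$, with $z_i\ge0$.

*Step 4: the leading terms.* Fix $v$ and write $y_\sigma=\xi_{v\sigma}$. The terms of $D_v[\xi]$ in which both words have length $|v|+1$ sum to $\sum_c\delta_c^2$, where $\delta_c\ge0$ is defined by
$$\delta_c^2=\sum_{\pi:\ \sigma_\pm\in\Sigma_c}\|t_\pi^*(y_{\sigma_+}-y_{\sigma_-})\|^2 .$$

Let $\sigma\in\Sigma_c$ and $t\in\mathcal T_\sigma$. If $t$ acts on a register other than the first, then (1) gives
$$t^*y_\sigma=\sum_{\sigma'\in\Sigma_c}b_{\sigma'}^{(1)*}t^*(y_\sigma-y_{\sigma'}).$$
Each of the $|\Omega|^2$ summands has norm at most $\delta_c/|\Omega|$. Hence $\|t^*y_\sigma\|\le|\Omega|\delta_c$.

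If $t$ acts on the first register, use instead
$$t^*y_\sigma=\sum_{\sigma'\in\Sigma_c}b_{\sigma'}^{(2)*}t^*(y_\sigma-y_{\sigma'})+t^*\sum_{\sigma'\in\Sigma_c}b_{\sigma'}^{(2)*}y_{\sigma'}.$$
The first term has norm at most $|\Omega|\delta_c$. By the previous case, the second has norm at most $M|\Omega|^2\delta_c$.

Thus $a_{v\sigma}\le2MS\delta_c$ for $\sigma\in\Sigma_c$. Since $4S^3\le M$,
$$\sum_c\delta_c^2\ge M^{-3}\sum_{\sigma\in\Sigma}a_{v\sigma}^2.\tag{2}$$

*Step 5: the other terms.* The recursion for $h_u$ gives $\|h_u^{(p)}\eta\|\le M^{2|u|}|\eta|_u$. If $\chi_\pi(\sigma)\ne0$ and $p$ is a register not used by $t_\pi$, then
$$\|h_u^{(p)}t_\pi^*\eta\|\le M^{2|u|+2}|\eta|_{\sigma u}.$$
For $u\ne\emptyset$ this follows by commuting the two factors. For $u=\emptyset$ it holds because one of $t_\pm$ lies in $\mathcal T_\sigma$. Consequently,
$$|\langle\eta,G^{12}(u,u')\eta'\rangle|\le M^{2(|u|+|u'|)}|\eta|_u|\eta'|_{u'},$$
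$$|\langle\eta,D(\sigma u,\sigma'u')\eta'\rangle|\le64S^2M^{4+2(|u|+|u'|)}|\eta|_{\sigma u}|\eta'|_{\sigma'u'}.$$

By Cauchy–Schwarz, for $i\ge1$ and $j,j'\ge0$,
$$\sum_{|v|=i-1}\Big(\sum_{|x|=j+1}a_{vx}\Big)\Big(\sum_{|x'|=j'+1}a_{vx'}\Big)\le S^{1+(j+j')/2}z_{i+j}z_{i+j'}.$$
Together with (2) and $64S^3\le M$, this yields
$$\Theta_i[\xi]\ge M^{-3}z_i^2-\sum_{(j,j')\ne(0,0)}M^{5+3(j+j')}z_{i+j}z_{i+j'}.\tag{3}$$
Inequality (3) also holds for $i=0$, by the bound on $G^{12}$ and the identity $G^{12}(\emptyset,\emptyset)=I$.

Put $Z=\sum_i\lambda^{2i}z_i^2$. Cauchy–Schwarz gives
$$\sum_i\lambda^{2i}z_{i+j}z_{i+j'}\le\lambda^{-j-j'}Z.$$
Multiplying (3) by $\lambda^{2i}$ and summing over $i$, we obtain
$$\Theta[\xi]\ge\Big(M^{-3}-M^5\big[(1-M^{-9})^{-2}-1\big]\Big)Z\ge(M^{-3}-3M^{-4})Z\ge0.\qquad\blacksquare$$

## 3. A PPT step that can be iterated

Let $\mathcal W$ be a countable set and $(e_w)$ the standard basis of $\ell^2(\mathcal W)$. A map $\Phi:B(\ell^2(\mathcal W))\to B(\mathcal H)$ is *summable* if it has the form
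$$\Phi(X)=\sum_{w,w'}\langle e_w,Xe_{w'}\rangle F_{w,w'},\qquad\|\Phi\|_{\rm sum}:=\sum_{w,w'}\|F_{w,w'}\|<\infty .$$
The operator norm of $\Phi$ is at most $\|\Phi\|_{\rm sum}$.

Such a map is a norm limit of truncations $X\mapsto\Phi(QXQ)$, where $Q$ is a finite-rank coordinate projection. If the kernel $F$ is positive, these truncations are CP by Choi's theorem, and so is $\Phi$. If $F$ is also *symmetric*, meaning $F_{w,w'}=F_{w',w}$, then $\Phi(X^{\mathsf T})=\Phi(X)$, so $\Phi$ is PPT.

Tensor products of summable maps are defined by tensoring their coefficients. This preserves positivity and symmetry of the kernels, and $\|\cdot\|_{\rm sum}$ is multiplicative.

Keep the notation of Section 2. Fix $\omega_0\in\Omega^2$ and put
$$\Sigma_\circ=[m]\times(\Omega^2\setminus\{\omega_0\}),\qquad\mathcal K'=\ell^2(\Sigma_\circ^*).$$
Let $Q_N$ be the projection onto the words of length at most $N$. For $A\subseteq\Omega^2$, let $\partial A\subseteq\Omega$ be the set of all coordinates of pairs in $A$. Thus $|\partial A|\le2|A|$.

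**Lemma 5.** Under the hypotheses of Lemma 4, there are an $(m,\Omega^2)$-system $s'$ on $\mathcal K'$ with $\|s'_{c,\omega}\|\le M^{19}$, and a summable map $\Phi:B(\mathcal K')\to B(\mathcal K^{\otimes4})$, with the following properties.

1. The kernel of $\Phi$ is positive and symmetric, and $\Phi(e_\emptyset e_\emptyset^*)=I$.
2. $\|\Phi\|_{\rm sum}\le2$, and $\|\Phi-\Phi(Q_N\cdot Q_N)\|_{\rm sum}\le M^{-2N}$ for every $N$.
3. Let $V'$ denote the subspaces defined by $s'$. For all $R$, $c$ and $A\subseteq\Omega^2$, and all bounded $X$ on $(\mathcal K')^{\otimes R}$,
$$\operatorname{ran}X\subseteq V_c'^{\,R}(A)\quad\Longrightarrow\quad\operatorname{ran}\Phi^{\otimes R}(X)\subseteq V_c^{4R}(\partial A).$$

**Proof.** Put $\Lambda=M^{18}$ and define
$$s'_\sigma e_w=\Lambda e_{w\sigma}\quad(\sigma\in\Sigma_\circ),\qquad s'_{c,\omega_0}=I-\sum_{\omega\ne\omega_0}s'_{c,\omega}.$$
This is an $(m,\Omega^2)$-system, and its operators have norm at most $1+S\Lambda\le M^{19}$. With $\Theta$ from Lemma 4, let $\Phi$ have coefficients
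$$F_{w,w'}=\Lambda^{-|w|-|w'|}\Theta(w,w')\qquad(w,w'\in\Sigma_\circ^*).$$
Property 1 is immediate. Property 2 follows from
$$\sum_{|w|+|w'|=L}\|F_{w,w'}\|\le(L+1)S^LM^{-3L}\le M^{-2L}.$$

For every $\sigma\in\Sigma$ we have
$$\Phi(s'_\sigma e_we_{w'}^*)=\Lambda^{-|w|-|w'|}\Theta(w\sigma,w').\tag{4}$$
For $\sigma\in\Sigma_\circ$ this is the definition, and for $\sigma=(c,\omega_0)$ it follows from (A2). By (A3), the operator (4) has range in $V_\sigma$.

To prove property 3, expand $X$ by columns in the product basis. This gives the norm-convergent series
$$\Phi^{\otimes R}(X)=\sum_{\mathbf w'}\Phi^{\otimes R}\big((Xe_{\mathbf w'})e_{\mathbf w'}^*\big).$$
The map $x\mapsto\Phi^{\otimes R}(xe_{\mathbf w'}^*)$ is bounded and linear. It therefore suffices to treat the vectors $x=s_{c,\omega}'^{(p)}e_{\mathbf w}$ with $\omega\in A$, whose span is dense in $V_c'^{\,R}(A)$. For such an $x$, the image is a tensor product whose $p$-th factor has the form (4) with $\sigma=(c,\omega)$. Its range lies in $V_c^{4R}(\partial A)$. $\blacksquare$

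## 4. Proof of Theorem 1

Fix $k$ and $r$, and put
$$R=4^k,\qquad n=2^k+rR.$$

### 4.1 Incompatible bases

**Lemma 6.** There are $m\le rn^R$, an $(m,[n])$-system on $\mathbb C^n$, and $\gamma>0$ with the following property. For every $r$-dimensional subspace $W\subseteq(\mathbb C^n)^{\otimes R}$ there is $c\in[m]$ such that
$$\operatorname{dist}\big(x,V_c^R(A)\big)\ge\gamma\|x\|\qquad\text{for all }x\in W\text{ and all }A\subseteq[n]\text{ with }|A|\le2^k.$$

**Proof.** For $g\in GL_n(\mathbb C)$, consider the operators $s_\alpha=g^{-1}E_{\alpha\alpha}g$, where $E_{\alpha\alpha}$ are the diagonal matrix units. They sum to $I$. The associated subspace $V^R(A)$ is the kernel of $g_A^{\otimes R}$, where $g_A$ is $g$ with the rows in $A$ deleted.

Call $g$ *good for $W$* if $g_A^{\otimes R}$ is injective on $W$ whenever $|A|\le2^k$. This condition is Zariski open in $g$ and in $W$.

Fix $W$ and $A$. Product functionals span the dual space, so some $r$ of them restrict to a basis of $W^*$. They have $rR\le n-|A|$ factors in total. Choose $g$ so that all these factors lie in the row space of $g_A$. Then $g_A^{\otimes R}$ is injective on $W$. Since $GL_n$ is irreducible, any finitely many subspaces $W$ have a common good $g$.

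Let $\mathcal Z_0$ be the Grassmannian of $r$-dimensional subspaces. Given a nonempty closed subvariety $\mathcal Z_{c-1}$, choose $g_c$ good for one point of each irreducible component. Let $\mathcal Z_c$ consist of the points of $\mathcal Z_{c-1}$ for which $g_c$ is not good. This set is closed and has smaller dimension. Hence $\mathcal Z_m$ is empty for some $m\le\dim\mathcal Z_0+1\le rn^R$.

Use the system defined by $g_1,\dots,g_m$. The function
$$W\longmapsto\max_c\ \min_{|A|\le2^k}\ \min_{x\in W,\ \|x\|=1}\operatorname{dist}\big(x,V_c^R(A)\big)$$
is continuous and positive on the compact Grassmannian. Let $\gamma$ be its minimum. $\blacksquare$

### 4.2 An exact chain in infinite dimension

Start with $\mathcal K_0=\mathbb C^n$, $\Omega_0=[n]$ and the system of Lemma 6. Put $\Omega_j=\Omega_{j-1}^2$. Let $M$ be at least $64(m|\Omega_k|)^3$ and at least the norm of every operator in the initial system. We will let $M\to\infty$ with $k$, $r$ and the initial system fixed.

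Apply Lemma 5 successively for $j=1,\dots,k$, using the parameter $M^{19^{j-1}}$ at step $j$. We obtain an $(m,\Omega_j)$-system $s^{[j]}$ on a space $\mathcal K_j$, with norms at most $M^{19^j}$, and a map
$$\Phi_j:B(\mathcal K_j)\to B(\mathcal K_{j-1}^{\otimes4}).$$
The spaces $\mathcal K_j$ do not depend on $M$. Define
$$\Psi_j=\Phi_j^{\otimes4^{k-j}},\qquad T=\Psi_1\circ\cdots\circ\Psi_k:\ B(\mathcal K_k)\to B\big((\mathbb C^n)^{\otimes R}\big).$$
Each $\Psi_j$ is PPT.

Let $e=e_\emptyset\in\mathcal K_k$, and put $u_{c,\omega}=s^{[k]}_{c,\omega}e$ for $\omega\in\Omega_k$. Then
$$\sum_\omega u_{c,\omega}=e\quad\text{for every }c,\qquad\|u_{c,\omega}\|\le M^{19^k}.\tag{5}$$

By Lemma 5(1), each $\Psi_j$ sends a rank-one projection to $I$. Thus $\Psi_j(I)\ge I$. Since $\Psi_k(ee^*)=I$, it follows that
$$T(ee^*)\ge I.\tag{6}$$

The set $A_\omega=\partial^k\{\omega\}\subseteq[n]$ has at most $2^k$ elements. Let $P_{c,\omega}$ be the orthogonal projection onto $V_c^R(A_\omega)^\perp$, where the subspace is defined by the initial system. Applying Lemma 5(3) $k$ times gives
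$$P_{c,\omega}\,T(u_{c,\omega}u_{c,\omega}^*)=0.\tag{7}$$

### 4.3 Truncation

Put $N=20^k$ and define the finite-dimensional spaces
$$H_0=(\mathbb C^n)^{\otimes R},\qquad H_j=(Q_N\mathcal K_j)^{\otimes4^{k-j}}\quad(1\le j\le k).$$
Restrict $\Psi_j$ to $B(H_j)$ and compress its output to $H_{j-1}$. This gives a PPT map $\widetilde\Psi_j:B(H_j)\to B(H_{j-1})$. Let
$$\widetilde T=\widetilde\Psi_1\circ\cdots\circ\widetilde\Psi_k .$$

On $B(H_k)$, the map $\widetilde T$ is obtained from $T$ by replacing every copy of every $\Phi_j$ with $\Phi_j(Q_N\cdot Q_N)$. By Lemma 5(2) and telescoping,
$$\|\widetilde T(X)-T(X)\|\le C_kM^{-2N}\|X\|\qquad(X\in B(H_k)),$$
where $C_k$ depends only on $k$.

The vectors $e$ and $u_{c,\omega}$ belong to $H_k$, and $N\ge19^k+1$. So (5), (6) and (7) imply, for large $M$,
$$\operatorname{Tr}\widetilde T(ee^*)\ge\tfrac12,\qquad\sum_{c,\omega}\operatorname{Tr}\big[P_{c,\omega}\widetilde T(u_{c,\omega}u_{c,\omega}^*)\big]=O(M^{-2}).\tag{8}$$

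Now let $K:H_k\to H_0$ have rank at most $r$. Apply Lemma 6 to an $r$-dimensional subspace containing its range. For the resulting $c$, (5) gives
$$\|Ke\|\le\sum_\omega\|Ku_{c,\omega}\|\le\gamma^{-1}\sum_\omega\|P_{c,\omega}Ku_{c,\omega}\|.$$
Hence every such $K$ satisfies
$$\|Ke\|^2\le\gamma^{-2}|\Omega_k|\sum_{c,\omega}\|P_{c,\omega}Ku_{c,\omega}\|^2.\tag{9}$$
The constant in (9) does not depend on $M$. If $\operatorname{SN}(\widetilde T)\le r$, summing (9) over Kraus operators contradicts (8) for large $M$. We may therefore fix $M$ so that
$$\operatorname{SN}(\widetilde\Psi_1\circ\cdots\circ\widetilde\Psi_k)>r.$$

### 4.4 A single unital channel

We combine the maps by a block shift, as in [CMW, O], and add a delay line to make the result unital.

Let $H=H_0\oplus\cdots\oplus H_k$ and $\nu=\dim H$. Define a PPT map $\Psi$ on $B(H)$ as follows. For $1\le j\le k$, it applies $\epsilon\widetilde\Psi_j$ to diagonal block $j$ and places the result in block $j-1$. It discards all other input blocks. Choose $\epsilon>0$ so that $\Psi(I)\le I$ and $\Psi^\dagger(I)\le I$, where $\dagger$ denotes the Hilbert–Schmidt adjoint. Put $q=1-\operatorname{Tr}\Psi(I)/\nu$.

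Define $\Phi$ on $B(H\otimes\mathbb C^{k+1})$ by sending an operator with diagonal blocks $X_0,\dots,X_k\in B(H)$ to the block-diagonal operator with blocks
$$\begin{aligned}
Y_0&=\Psi(X_0)+\nu^{-1}(\operatorname{Tr}X_k)\,(I-\Psi(I)),\\
Y_1&=\nu^{-1}\big[\operatorname{Tr}X_0-\operatorname{Tr}\Psi(X_0)+(1-q)\operatorname{Tr}X_1\big]\,I,\\
Y_i&=\nu^{-1}\big[q\operatorname{Tr}X_{i-1}+(1-q)\operatorname{Tr}X_i\big]\,I\qquad(2\le i\le k).
\end{aligned}$$
Every term other than $\Psi(X_0)$ defines an EB map, so $\Phi$ is PPT. Direct substitution shows that $\Phi$ is unital and trace preserving.

Leaving block $0$ and returning to it takes at least $k+1$ steps. So the corner of $\Phi^k$ from block $0$ to block $0$ is $\Psi^k$. The corner of $\Psi^k$ from $H_k$ to $H_0$ is $\epsilon^k\widetilde T$. Taking corners cannot increase Schmidt number, so $\operatorname{SN}(\Phi^k)>r$.

Finally, every alphabet used has at most $mn^{2^k}\le n^{2R}$ letters. Thus $\dim Q_N\mathcal K_j\le n^{2RN}$, and
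$$d=(k+1)\nu\le(k+1)^2n^{2R^2N}.$$
Since $R=4^k$, $N=20^k$ and $n\le(2r)^{2k+1}$, this is at most $(2r)^{C^k}$ for an absolute constant $C$. $\blacksquare$

## 5. Proof of Corollary 2

Let $\Phi_{(k)}$ be the channel of Theorem 1 with $r=1$.

(1) Its EB index exceeds $k$, and its dimension is at most $2^{C^k}$. A direct sum with a completely depolarizing channel gives an example in every larger dimension. Here and below, direct sums of maps discard off-diagonal blocks.

(2) Take $\bigoplus_k\Phi_{(k)}$ on the trace-class operators of the direct sum of the underlying spaces. Its $k$-th power has the corner $\Phi_{(k)}^k$, which is not EB.

(3) Tensor powers of $\Phi_{(k)}$ are unital PPT channels. If $\rho$ is the entangled Choi state of $\Phi_{(k)}^k$, then the $k$-th power of $\Phi_{(k)}^{\otimes t}$ has Choi state $\rho^{\otimes t}$. The trace distance of $\rho^{\otimes t}$ from the separable states tends to $1$, as in Beigi and Shor [BS]. We recall a short argument.

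Write an entanglement witness for $\rho$ as $\sum_{a,b}w_{ab}E_a\otimes F_b$, with real coefficients and local POVMs $(E_a)$ and $(F_b)$. Measure the $t$ pairs in turn, scoring $w_{ab}$ for outcome $(a,b)$. On $\rho^{\otimes t}$, the average score concentrates at some $-\delta<0$.

A separable state remains separable after conditioning on local outcomes, so each of its scores has nonnegative conditional mean. By Azuma's inequality, its average score is below $-\delta/2$ with probability tending to zero, uniformly over separable states. $\blacksquare$

## 6. Proof of Theorem 3

**Proposition 7.** Fix $n$ and $\eta>0$. Let $\rho$ be the normalized Choi matrix of a nonzero composition of $k$ PPT maps with input algebra $M_n$. Then $\rho$ is within
$$2n^{5/2}\eta+O_{n,\eta}(k^{-1/2})$$
of a separable state in trace norm. The bound does not depend on the intermediate or output dimensions.

**Proof.** *Normalization.* Write the composition as $\Phi_k\circ\cdots\circ\Phi_1$. By continuity, we may add a small positive multiple of $X\mapsto(\operatorname{Tr}X)I$ to each factor. Put $Y_k=I$ and $Y_{j-1}=\Phi_j^\dagger(Y_j)>0$. Replace $\Phi_j$ by the PPT channel
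$$X\mapsto Y_j^{1/2}\,\Phi_j\big(Y_{j-1}^{-1/2}XY_{j-1}^{-1/2}\big)\,Y_j^{1/2}.$$
For a suitable initial state $\rho_0$, the states $\rho_j=(\mathrm{id}\otimes\Phi_j)(\rho_{j-1})$ then satisfy $\rho_k=\rho$. Local channels preserve separability and contract trace distance. It therefore suffices to find one $j$ for which $\rho_j$ is close to separable.

For $a\in M_n$, put
$$\varphi_j(a)=\operatorname{Tr}_1[(a\otimes I)\rho_j],\qquad\tau_j=\varphi_j(I).$$
The state $\tau_j$ is invertible for $j\ge1$. Fix a Hermitian Hilbert–Schmidt orthonormal basis $a_1,\dots,a_{n^2}$ of $M_n$.

*A step that loses little information.* Define
$$J_j=\sum_\mu\ \sup_{x=x^*}\Big(2\operatorname{Tr}[x\varphi_j(a_\mu)]-\operatorname{Tr}[x^2\tau_j]\Big).$$
Since $(a_\mu\otimes I-I\otimes x)^2\ge0$, we have $0\le J_j\le n^2$. Choose $j\ge1$ with $J_{j-1}-J_j\le n^2/k$, and abbreviate $\varphi=\varphi_j$ and $\tau=\tau_j$.

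The maximizers $x_\mu$ in $J_j$ satisfy
$$\varphi(a_\mu)=\tfrac12(x_\mu\tau+\tau x_\mu).\tag{10}$$
Evaluating (10) on eigenvectors of $x_\mu$, and using $-\tau\le\varphi(a_\mu)\le\tau$, gives $\|x_\mu\|\le1$.

Let $E=\Phi_j^\dagger$, a unital PPT map. Using $E(x_\mu)$ as test operators in $J_{j-1}$ gives
$$\sum_\mu\operatorname{Tr}\big[\tau_{j-1}\big(E(x_\mu^2)-E(x_\mu)^2\big)\big]\le n^2/k.\tag{11}$$

Fix $0\le a\le I$ and put $\psi=\varphi_{j-1}(a)$, so that $0\le\psi\le\tau_{j-1}$. Consider the sesquilinear forms
$$B_1(y,x)=\operatorname{Tr}\psi\big(E(y^*x)-E(y)^*E(x)\big),\qquad B_2(y,x)=\operatorname{Tr}\psi\big(E(xy^*)-E(y)^*E(x)\big).$$
They are positive semidefinite, by the Schwarz inequality for $E$ and for $X\mapsto E(X^{\mathsf T})$ respectively. Their difference is $\operatorname{Tr}\big(y^*[x,\varphi(a)]\big)$. We have $B_i(y,y)\le\|y\|^2$, and (11) gives $B_i(x_\mu,x_\mu)\le n^2/k$. By Cauchy–Schwarz,
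$$\big\|[x_\mu,\varphi(a)]\big\|_1\le2n/\sqrt k.\tag{12}$$

*Measuring the $x_\mu$.* Choose finitely many real smooth functions $f_y$, indexed by real numbers $y$, with $\operatorname{supp}f_y\subseteq[y-\eta,y+\eta]$ and $\sum_yf_y^2=1$ on $[-1,1]$. Write $X\approx X'$ when $\|X-X'\|_1=O_{n,\eta}(k^{-1/2})$.

For Hermitian $x$ we have $\|[e^{itx},X]\|_1\le|t|\,\|[x,X]\|_1$. By (12), linearity and Fourier inversion, $[L,\varphi(a)]\approx0$ whenever $\|a\|\le1$ and $L$ is a product of at most $n^2$ operators of the form $f_y(x_\mu)$. With (10), this gives
$$L\varphi(a_\mu)\approx\varphi(a_\mu)L\approx x_\mu\tau L\approx x_\mu L\tau.\tag{13}$$

For $\mathbf y=(y_1,\dots,y_{n^2})$, set
$$K_{\mathbf y}=f_{y_{n^2}}(x_{n^2})\cdots f_{y_1}(x_1),\qquad\rho_{\mathbf y}=(I\otimes K_{\mathbf y})\rho_j(I\otimes K_{\mathbf y})^*,\qquad\tau_{\mathbf y}=K_{\mathbf y}\tau K_{\mathbf y}^*.$$
Then $\sum K_{\mathbf y}^*K_{\mathbf y}=\sum K_{\mathbf y}K_{\mathbf y}^*=I$. Since $\rho_j=\sum_\mu a_\mu\otimes\varphi(a_\mu)$, approximate commutation gives $\sum_{\mathbf y}\rho_{\mathbf y}\approx\rho_j$.

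For each $\mu$, we claim that
$$\sum_{\mathbf y}\big\|K_{\mathbf y}\big(\varphi(a_\mu)-y_\mu\tau\big)K_{\mathbf y}^*\big\|_1\le\eta+O_{n,\eta}(k^{-1/2}).\tag{14}$$
First remove the factors with index greater than $\mu$, using $\sum_y\|f_y(x)Xf_y(x)\|_1\le\|X\|_1$ for Hermitian $X$ and Hermitian contractions $x$. Next apply (13) with $L=f_{y_{\mu-1}}(x_{\mu-1})\cdots f_{y_1}(x_1)$. Up to the stated error, the remaining sum is
$$\sum_{y_1,\dots,y_\mu}\big\|(x_\mu-y_\mu)f_{y_\mu}(x_\mu)\,L\tau L^*f_{y_\mu}(x_\mu)\big\|_1.$$
This is at most $\eta$, because $x_\mu-y_\mu$ has norm at most $\eta$ on the range of $f_{y_\mu}(x_\mu)$. This proves (14).

Put $\alpha_{\mathbf y}=\sum_\mu y_\mu a_\mu$. Since $\|a_\mu\|_1\le\sqrt n$, (14) gives
$$\sum_{\mathbf y}\|\rho_{\mathbf y}-\alpha_{\mathbf y}\otimes\tau_{\mathbf y}\|_1\le n^{5/2}\eta+O_{n,\eta}(k^{-1/2}).$$
For each nonzero $\rho_{\mathbf y}$, replace $\alpha_{\mathbf y}$ by the state $\operatorname{Tr}_2\rho_{\mathbf y}/\operatorname{Tr}\rho_{\mathbf y}$. Taking the partial trace shows that this at most doubles the error. After the replacement, $\sum\alpha_{\mathbf y}\otimes\tau_{\mathbf y}$ is a separable state. $\blacksquare$

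**Proof of Theorem 3.** (1) Every EB map factors through a dephasing map, which is PPT and idempotent. So it belongs to every $\mathcal C_k(M_n)$. The converse follows from Proposition 7 by letting $k\to\infty$ and then $\eta\to0$.

(2) The inclusion holds because a composition of PPT maps is PPT. A strict inclusion in one dimension persists in all larger dimensions, by padding with zeros and taking corners.

Suppose, then, that $\mathcal C_{k+1}(M_n)=\mathcal C_k(M_n)$ for every $n$. Taking corners gives the same equality for maps between matrix algebras of different sizes. We can therefore repeatedly approximate $k$ consecutive factors by $k+1$ factors. This shows that $\mathcal C_k(M_n)=\mathcal C_j(M_n)$ for all $j\ge k$. By part (1), every composition of $k$ PPT maps on $M_n$ is then EB, contradicting Theorem 1. $\blacksquare$

We do not know the true growth rate of the largest EB index in dimension $d$. Nor do we know whether, for fixed $n\ge3$, the sequence $\mathcal C_k(M_n)$ reaches the EB cone after finitely many steps.
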